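# The complexity of multistage stochastic convex optimization and control

Claude

*Autonomous unpublished manuscript*

**Abstract.** Shin, Na and Anitescu showed that stochastic model predictive control is near-optimal with a short prediction window. Its scenario tree is still exponential in that window. We determine how much of this cost is unavoidable for convex problems with exogenous noise.

1. Regret $\varepsilon$ per stage costs $e^{\Theta(K)}$ samples per stage. Here $K=1/\varepsilon$ for Lipschitz costs, $K=1/\sqrt\varepsilon$ for smooth costs, and $K=\sqrt\kappa\log(1/\varepsilon)$ for costs with condition number $\kappa$.
2. For a fixed number $T$ of stages, the minimax sample complexity is $\Theta_T(\varepsilon^{-2(T-1)})$. The curse of the horizon predicted by Shapiro and Nemirovski therefore holds for every algorithm.
3. Multistage stochastic linear programming is PSPACE-hard even to approximate, with only independent fair coins in the right-hand side. This proves a conjecture of Dyer and Stougie. Input-constrained linear-quadratic control is PSPACE-hard as well.

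## 1. Model, previous work and results

### 1.1 Model

Let $\xi_1,\dots,\xi_T$ be a finitely supported process with $\xi_1$ deterministic. Arbitrary dependence is allowed, and none of our upper bounds depends on the size of the support. A *node* is a history $h=(\xi_1,\dots,\xi_t)$ of positive probability. Its parent is $h^-$, and $h_t$ denotes the random node at stage $t$.

A policy chooses $x_t\in X_t$ after seeing $h_t$, possibly using independent randomization. Its cost is
$$
J(x)=\mathbb E\sum_{t=1}^T f_{h_t}(x_{t-1},x_t),\qquad x_0=0. \tag{1}
$$
Each $X_t$ is a known nonempty compact convex subset of a Euclidean unit ball. Each $f_h$ is finite and convex on the whole space. The *regret* is $J(x)-J^*$, where $J^*$ is the cost of the best policy. We consider three classes.

- **Lip:** every $f_h$ is 1-Lipschitz.
- **Sm:** every $\nabla f_h$ is 1-Lipschitz, and $\|\nabla f_h(0)\|\le1$.
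- **SC($\kappa$):** as in Sm, and $f_h(x',x)-\|x\|^2/(2\kappa)$ is convex.

An algorithm learns about the process through a simulator. A *call* at any node already encountered returns an independent child, drawn from the conditional law. The algorithm sees the whole function $f_h$ at each encountered node. Our sample lower bounds allow unlimited computation.

### 1.2 Previous work

**Long horizons.** For unconstrained, stabilizable and detectable linear-quadratic systems, Shin, Na and Anitescu [1] obtain regret $\varepsilon T$ with a window of length $O(\log(1/\varepsilon))$. With $b$ outcomes per stage, their tree has $\varepsilon^{-O(\log b)}$ nodes. They leave constraints and sparser trees open. For Lipschitz problems of the form (1), Zhang and Jaillet [2] use $e^{O(1/\varepsilon^2)}$ oracle calls per stage. Cetin, Chen and Goldberg [3] obtain $\exp(\mathrm{poly}(1/\varepsilon))$ for packing problems.

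**Fixed horizons.** Nested sampling uses about $\varepsilon^{-2(T-1)}$ scenarios [4, 5]. Shapiro and Nemirovski [4] argued on this basis that multistage programs are intractable. The known lower bound of this order concerns sample average approximation only [6]. Şen, Hu and Kuhn [7] recently removed $T$ from the exponent of $1/\varepsilon$ for a related compositional problem, with the stated aim of doing the same for multistage optimization.

Polynomial dependence on $T$ is known under structural assumptions in fixed dimension [8, 9]. The exponential lower bound for Markov decision processes [10] uses decision-dependent transitions. I know of no earlier superpolynomial sample lower bound for general algorithms in model (1).

**Computation.** Two-stage stochastic linear programming is #P-hard [11, 12, 13]. Dyer and Stougie [11] proved PSPACE-hardness of multistage problems whose probabilities depend on earlier decisions. They conjectured it for the standard, decision-independent problem.

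### 1.3 Results

Below, $c,C,\varepsilon_0$ denote positive absolute constants.

Let $N(\varepsilon,T)$ be the least $N$ such that some online controller, making at most $NT$ calls in total, has regret at most $\varepsilon T$ on every $T$-stage instance of a given class.

**Theorem 1 (long horizons).** *Let $\varepsilon\le\varepsilon_0$, and define $K$ by the table.*

| Class | $K$ |
|---|---|
| Lip | $1/\varepsilon$ |
| Sm | $1/\sqrt\varepsilon$ |
| SC($\kappa$), with $\kappa\ge96$ and $\varepsilon\le\kappa^{-2}$ | $\sqrt\kappa\,\log(1/\varepsilon)$ |

*For all $T\ge CK$,*
$$e^{cK}\le N(\varepsilon,T)\le e^{CK}.$$
*The upper bound holds for every $T$. It is attained with at most $e^{CK}$ calls at each stage, looking at most $CK$ stages ahead. The lower bound holds on trees with at most two children per node, in dimension $\mathrm{poly}(1/\varepsilon)$, or $\mathrm{poly}(\kappa)$ in the third class.*

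Thus constrained, well-conditioned problems cost $\varepsilon^{-\Theta(\sqrt\kappa)}$ samples per stage. This is polynomial in $1/\varepsilon$ for arbitrary noise, and the degree must grow with the condition number.

Next let $M(\varepsilon,T)$ be the number of calls needed, over the class Lip, to find a first-stage decision with expected suboptimality at most $\varepsilon$. The later decisions are assumed optimal.

**Theorem 2 (fixed horizons).** *For $T\ge2$ and $\varepsilon\le 2^{-8}T^{-1/2}$,*
$$
\Big(\frac{c}{T\varepsilon^2}\Big)^{T-1}\le M(\varepsilon,T)\le\Big(\frac{CT^2}{\varepsilon^2}\Big)^{T-1}.
$$
*The lower bound holds in dimension $O(T^2/\varepsilon^2)$. Moreover, multistage linear programs in Lip with $\mathrm{poly}(T)$ variables and constraints require $2^{T-1}$ calls whenever $\varepsilon<1/(64\sqrt T)$.*

The lower bounds are new. The upper bound is essentially due to Lan and Zhou [5], and we include a short proof in our model.

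**Theorem 3 (computation).** *Let $\xi_2,\dots,\xi_T$ be independent fair bits.*

*(a) Consider minimizing the expectation of one coordinate of $x_T$, over nonanticipative policies satisfying*
$$
D_tx_{t-1}+E_tx_t=b_t(\xi_t),\qquad x_t\in[0,1]^n. \tag{2}
$$
*All entries lie in $\{0,\pm1\}$. They are deterministic, except that one entry of $b_t$ equals $\xi_t$. It is PSPACE-hard to distinguish optimal value $0$ from optimal value at least $0.9$. This holds even if every feasible partial solution extends under every future outcome.*

*(b) Consider finite-horizon convex linear-quadratic control with deterministic time-varying matrices, additive disturbances $d_t(\xi_t)$, and inputs in $[0,1]^n$. It is PSPACE-hard to distinguish optimal cost at most $0.1$ from optimal cost at least $0.8$. This holds even with polynomially bounded data, control weights $\succeq I/\mathrm{poly}$, and system matrices satisfying $A_{t+1}A_t=0$.*

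Without the input constraint, the problem in (b) is solved by a Riccati recursion.

Our method also removes the dependence on the support size in the model of [1].

**Corollary 4.** *Assume the hypotheses of [1], with their constants $L,\alpha,\gamma$. Suppose the initial condition is zero, the additive data satisfy $\|p(\xi_t)\|\le1$, and the stabilizing gains are known. Then for $\varepsilon\le1/2$, regret $\varepsilon T$ is achievable with $\varepsilon^{-C(L,\alpha,\gamma)}$ calls per stage.*

## 2. The hard instances

We hide a secret at the root of a tree by sharing it recursively among descendants. Only the leaves can be observed, and a small set of leaves reveals nothing about the secret. Each decision is a convex combination of claims about the shares. A false claim about a secret forces false claims about almost all its shares. That implication is a linear inequality, so it survives convexification.

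The sharing scheme is Shamir's [14]. Its use here is inspired by algebraic query lower bounds [15].

### 2.1 Sharing schemes

An *$(m,d,\delta)$-scheme* over $\mathbb F_q$ is a linear space of words $(c_0;c_1,\dots,c_m)$ with two properties.

- **(P)** For every $S\subseteq[m]$ with $|S|<d$, some word has $c_0=1$ and vanishes on $S$.
- **(D)** If $c_0\ne0$, at most $\delta m$ of $c_1,\dots,c_m$ are zero.

**Lemma 5.** *Let $q$ be prime and $d\ge1$.*

*(i) If $d\le m<q$, there is an $(m,d,(d-1)/m)$-scheme with $q^d$ words.*

*(ii) If $m\ge8d$ and $q\ge(m/d)^2$, there is an $(m,d,8d/m)$-scheme.*

*Proof.* For (i), evaluate the polynomials of degree less than $d$ at $0,1,\dots,m$. Interpolation gives (P), and counting roots gives (D).

For (ii), we use a random code, as in [16]. Fix a nonzero $g_0\in\mathbb F_q^{3d}$, draw $g_1,\dots,g_m$ independently and uniformly, and take the words $c_i=\langle a,g_i\rangle$ for $a\in\mathbb F_q^{3d}$.

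Property (P) fails only if $g_0$ lies in the span of some $d$ of the random vectors. This has probability at most $(em/d)^dq^{-2d}\le q^{-d}$. Property (D) fails only if some $a\neq0$ is orthogonal to $8d$ of them. This has probability at most $q^{3d}(em/(8d))^{8d}q^{-8d}\le q^{-d}$. The two probabilities sum to less than one. ∎

### 2.2 An episode

Fix integers $b\ge2$ and $k,\ell\ge1$, and a scheme with $m=b^k$. Fix real parameters satisfying
$$
0<\eta\le\tfrac12,\qquad \delta\le\eta/2,\qquad \lambda>0,\qquad 0\le\mu\le\lambda\eta/6. \tag{3}
$$
An *episode* has $H=1+k\ell$ stages. At each transition, the process moves from $h$ to a uniformly random child $hr$, with $r\in[b]$.

**Labels.** The nodes at stages $1,1+k,\dots,1+k\ell$ form an $m$-ary tree of depth $\ell$. A *labeling* assigns an element of $\mathbb F_q$ to each of these nodes. We require that each nonleaf label, followed by the labels of its $m$ successors in lexicographic order, is a word of the scheme. The labelings form a vector space.

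**Vectors.** For a string $s\in\mathbb F_q^j$, put
$$\phi(s)=j^{-1/2}(e_{s_1},\dots,e_{s_j})\in\mathbb R^{qj}.$$
This is a unit vector, and $\langle\phi(s),\phi(s')\rangle$ is the fraction of positions where $s$ and $s'$ agree.

Given a labeling, attach two unit vectors $w_h,v_h$ to every node:

- At a nonleaf, $v_h$ is $\phi$ of the string of labels of the descendants of $h$ at the next labeled stage.
- At a labeled node, $w_h$ is $\phi$ of its own label.
- At unlabeled nodes and at leaves, the missing vector is defined by $w_h=v_h$.

Let $S_r$ split a vector into $b$ equal consecutive blocks and return $\sqrt b$ times block $r$. Then
$$
w_{hr}=S_rv_h,\qquad \frac1b\sum_{r=1}^b S_r^\top S_r=I. \tag{4}
$$

**Feasible sets.** Let $P_t$ be the convex hull of the pairs $(w_h,v_h)$, over all stage-$t$ nodes and all labelings. Put
$$a_t=\tfrac12(1-\eta)^{H+1-t},\qquad X_t=a_tP_t.$$
These sets lie in the unit ball and do not depend on the labeling. Note that $a_t-a_{t-1}=\eta a_t$.

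**Costs.** Write $x_t=(p_t,y_t)$. At a stage-$t$ node $h$ reached by branch $r$, the cost is
$$
f_h=\mathbf 1_{t>1}\,\psi_t(p_t-S_ry_{t-1})+\frac\mu2\|x_t\|^2-\mathbf 1_{t=H}\,\lambda a_{H+1}\langle v_h,y_H\rangle. \tag{5}
$$
We use either the *norm penalty* $\psi_t(z)=\lambda a_t\|z\|$ or the *quadratic penalty* $\psi_t(z)=\frac{\lambda}{2\eta}\|z\|^2$. If $k=1$, every $w_h$ is a coordinate vector, and we may also use $\|z\|_\infty$ in the norm penalty. In all cases,
$$
\lambda a_tw_h\in\partial\psi_t(\eta a_tw_h). \tag{6}
$$

Only the leaf costs depend on the labeling, and each depends on a single leaf label. The observation $\xi_t$ consists of the branch $r$, together with the leaf label when $t=H$.

The map $(y,p)\mapsto p-S_ry$ has norm $\sqrt{1+b}$. This gives two normalizations.

- With a norm penalty, $\mu=0$ and $\lambda=b^{-1/2}$, the Lipschitz constant is at most $\frac\lambda2\sqrt{b+2}\le1$. The episode is in Lip.
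- With the quadratic penalty, $b=2$ and $\lambda=\eta/4$, the Hessian has norm at most $3/4+\mu\le1$, and $\|\nabla f_h(0)\|\le\lambda/2$. The episode is in Sm, and in SC($1/\mu$) if $\mu>0$.

### 2.3 A good first decision reveals the secret

Fix a labeling, and let $x^\circ(h)=a_t(w_h,v_h)$ be the truthful policy. For any policy, define the incoming and outgoing errors
$$
\iota_t=1-\langle w_{h_t},p_t\rangle/a_t,\qquad o_t=1-\langle v_{h_t},y_t\rangle/a_t.
$$

**Lemma 6.** *Every policy, even one that knows the labeling, satisfies*
$$J(x)-J(x^\circ)\ge\lambda a_1^2\,\mathbb E\iota_1.$$

*Proof.* We first show that
$$
o_t\ge(1-\delta)\iota_t\ge0. \tag{7}
$$
Both errors are affine in $x_t$, so it suffices to check the points generating $P_t$. At unlabeled stages and at the last stage, $o_t=\iota_t\ge0$. At the other stages, a generating point comes from a word of the scheme. If that word has the true $c_0$, then $\iota_t=0\le o_t$. Otherwise $\iota_t=1$, and (D), applied to its difference from the true word, gives $o_t\ge1-\delta$.

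Now bound each term of (5) below by its tangent at $x^\circ$. The argument of $\psi_t$ at $x^\circ$ is $\eta a_tw_{h_t}$. The branch $r$ is uniform and independent of $(h_{t-1},y_{t-1})$, so (4) gives
$$\mathbb E\langle w_{h_t},S_ry_{t-1}\rangle=a_{t-1}(1-\mathbb Eo_{t-1}).$$
By (6), the expected excess of the penalty at stage $t>1$ is at least
$$\lambda a_t\,\mathbb E[a_{t-1}o_{t-1}-a_t\iota_t].$$
The excess of the regularizer is at least $-\mu a_t^2(\iota_t+o_t)$. The excess of the terminal term equals $\lambda a_{H+1}a_Ho_H$. Summing,
$$
J(x)-J(x^\circ)\ge\lambda a_1^2\mathbb E\iota_1+\sum_{t=1}^Ha_t^2\,\mathbb E\Big[\lambda\Big(\frac{o_t}{1-\eta}-\iota_t\Big)-\mu(\iota_t+o_t)\Big].
$$
By (3) and (7), $\iota_t\le o_t/(1-\eta/2)\le2o_t$. Also $\frac1{1-\eta}-\frac1{1-\eta/2}\ge\frac\eta2$. Each bracket is therefore at least $(\lambda\eta/2-3\mu)o_t\ge0$. ∎

### 2.4 Few samples reveal nothing

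**Lemma 7.** *Draw the labeling uniformly. Condition on any transcript of an adaptive algorithm in which fewer than $d^\ell$ leaves have been seen. Then the root label is uniform, and any first decision based on that transcript has conditional expected error $\mathbb E\iota_1\ge1/2$.*

*Proof.* We claim that for every set $S$ of fewer than $d^\ell$ leaves, some labeling $\sigma$ vanishes on $S$ and has root label 1. We induct on $\ell$. For $\ell=0$, the set $S$ is empty and the claim is trivial.

For $\ell\ge1$, call a successor of the root *heavy* if its subtree contains at least $d^{\ell-1}$ elements of $S$. Fewer than $d$ successors are heavy. By (P), there is a word with $c_0=1$ that vanishes at all of them. Label the heavy subtrees by zero. Label each other subtree $i$ by $c_i$ times the labeling given by induction. This proves the claim.

Now fix the algorithm's coins and all random branches. The labelings producing a given transcript are exactly those with prescribed values on the set $S$ of leaves seen. This set of labelings is invariant under adding multiples of $\sigma$, so the root label is uniform. Finally, $p_1/a_1$ is a probability vector on $\mathbb F_q$. The conditional mean of $\iota_1$ is therefore $1-1/q$. ∎

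## 3. Sample lower bounds

### 3.1 The lower bounds in Theorem 2

Take one episode with $k=1$, $b=m$ and $H=T$. Use the $\ell_\infty$ penalty with $\eta=1/(2T)$, $\mu=0$ and $\lambda=m^{-1/2}$. Then $a_1\ge1/4$.

Suppose an algorithm makes fewer than $d^{T-1}$ calls, and extend its first decision optimally. By Lemmas 6 and 7, its expected suboptimality, averaged over labelings, is at least
$$
\frac{\lambda a_1^2}{2}\ge\frac1{32\sqrt m}. \tag{8}
$$
The same bound then holds for some fixed labeling.

For the first assertion, use Lemma 5(ii) with
$$d=\lfloor 2^{-16}/(T\varepsilon^2)\rfloor\ge1,\qquad m=32Td,$$
and a prime $q$ between $(32T)^2$ and $2(32T)^2$. Then $\delta=\eta/2$, and (8) is at least $\sqrt2\,\varepsilon$. So $d^{T-1}$ calls are necessary. The dimension is at most $q(m+1)=O(T^2/\varepsilon^2)$.

For the second assertion, use Lemma 5(i) with $d=2$, $m=4T$ and a prime $q\in(4T,8T]$. Again $\delta=\eta/2$. Each $P_t$ has at most $q^2$ vertices, and each cost is a maximum of at most $2q$ linear functions. The instance is thus a multistage linear program of polynomial size. By (8), fewer than $2^{T-1}$ calls leave an error of at least $1/(64\sqrt T)$. ∎

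### 3.2 The lower bound in Theorem 1

Given $\eta$, set $j=\lceil\log_2(2/\eta)\rceil$. Take $b=2$, $k=2j$, $m=4^j$ and $d=2^j$. Use Lemma 5(i) with a prime $q\in(m,2m]$. Then $\delta\le1/d\le\eta/2$, the dimension is $O(\eta^{-4})$, and $d^\ell=2^{(H-1)/2}$.

For a real target length $W\ge2k+2$, choose $\ell=\lfloor(W-1)/k\rfloor$. This gives $1+W/2\le H\le W$.

For $T\ge W$, concatenate $R=\lfloor T/H\rfloor\ge T/(2H)$ episodes with independent uniform labelings. No cost couples different episodes. Fill any remaining stages with $X_t=\{0\}$ and cost $\frac\mu2\|x_t\|^2$.

Call an episode *exposed* if at least $d^\ell$ of its leaves have been seen before its first decision. Only simulator calls can reveal these leaves, and each call reveals at most one. If $N\le d^\ell/(4H)$, then at most $NT/d^\ell\le R/2$ episodes are exposed.

Apply Lemma 6 to every episode and Lemma 7 to the unexposed ones. The regret, averaged over labelings, is at least $R\lambda a_1^2/4$. Since $1-\eta\ge e^{-2\eta}$, we obtain
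$$
N\le\frac{2^{W/4}}{4W}\quad\Longrightarrow\quad\frac{\text{worst-case regret}}{T}\ge\frac{\lambda e^{-4\eta W}}{32W}. \tag{9}
$$

It remains to choose the parameters.

**Lip.** Use the Euclidean norm penalty with $\eta=1/W$, $\lambda=2^{-1/2}$ and $\mu=0$. The regret bound in (9) is a constant times $1/W$. It exceeds $\varepsilon$ for $W=c/\varepsilon$.

**Sm.** Use the quadratic penalty with $\eta=1/W$, $\lambda=\eta/4$ and $\mu=0$. The bound is a constant times $1/W^2$. It exceeds $\varepsilon$ for $W=c/\sqrt\varepsilon$.

**SC($\kappa$).** Use the quadratic penalty with $\eta=\sqrt{24/\kappa}$, $\lambda=\eta/4$ and $\mu=1/\kappa$. These satisfy (3). Take $W=\log(1/\varepsilon)/(20\eta)$. Since $\eta W\le e^{\eta W}$, the bound is at least
$$
\frac{\eta^2}{128}e^{-5\eta W}=\frac{3\varepsilon^{1/4}}{16\kappa}\ge\frac3{16}\varepsilon^{3/4}>\varepsilon.
$$

In each case $W=\Theta(K)$. For small enough $\varepsilon_0$, we have $W\ge2k+2$; in the third case this uses that $\eta k$ is bounded. We also have $2^{W/4}/(4W)\ge e^{cK}$. ∎

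Two consequences concern predictive control directly.

First, a controller that samples fewer than $W/2$ stages ahead never exposes an episode. A prediction window of order $K$ is therefore necessary, whatever the number of calls.

Second, the instances in SC($\kappa$) are linear-quadratic control problems. Take $x_t$ as the input. Let the state store $S_ry_{t-1}$ and the previous argument of $\psi$, whose cost is charged one stage later. Consecutive system matrices then multiply to zero, so stabilizability and detectability hold. The only feature added to the model of [1] is a polytopic input constraint.

## 4. Upper bounds

We run a first-order method on the whole scenario tree and evaluate its iterates only where they are needed, as in [2, 3]. The method itself uses exact gradients, so it keeps its accelerated rate. We then estimate its iterates by a recursive multilevel scheme, in the spirit of [17, 18, 7], at a constant multiplicative cost per iteration.

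### 4.1 Simulating a local iteration

**Lemma 8.** *Let $\Lambda\ge1$. Suppose $z^0(h)$ is known at $h$, $\|z^0(h)\|\le2$, and*
$$
z^{j+1}(h)=\Pi_h\Big(\mathbb E\big[G_{j,h,h'}\big(z^j(h^-),z^j(h),z^j(h')\big)\,\big|\,h\big]\Big), \tag{10}
$$
*where $h'$ is a random child. Missing arguments at the root and leaves are omitted. Assume that:*

- *the maps are known once their nodes have been encountered;*
- *$\Pi_h$ is 1-Lipschitz and $\|\Pi_h(0)\|\le2$;*
- *each $G$ is $\Lambda$-Lipschitz in each argument, and $\|G(0,0,0)\|\le\Lambda$.*

*Then for $j\ge1$ and $0<\sigma\le1$, one can estimate $z^j(h)$ with root mean square error at most $\sigma$ using $(C\Lambda)^{3j}\sigma^{-3}$ calls. The estimate lies in the range of $\Pi_h$, and only nodes within distance $j$ of $h$ are visited.*

*Proof.* We define estimators $Z^j_n(h)$ for all $n\ge0$, starting from $Z^0_n=z^0$. Given a sampled child $h'$, put
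$$
Y_l=G_{j,h,h'}\big(Z^j_l(h^-),Z^j_l(h),Z^j_l(h')\big),\qquad Y_{-1}=0,
$$
using fresh recursive evaluations. Let $\overline D_l$ be the average of $6^{n-l}$ independent copies of $Y_l-Y_{l-1}$. Within each copy, both terms use the same child. Different levels $l$ are independent. Set
$$Z_n^{j+1}(h)=\Pi_h\Big(\sum_{l=0}^n\overline D_l\Big).$$

Let $B_j=2(16\Lambda)^j$. We show by induction on $j$ that, at every node,
$$\|z^j(h)\|\le B_j,\qquad \|Z^j_n(h)-z^j(h)\|_{L^2}\le B_j2^{-n},$$
and that $Z^j_n$ uses at most $28^j8^n$ calls. All three statements hold for $j=0$.

Let $Y$ be the value of $G$ at the exact iterates, with the same child. Then $\|Y\|\le4\Lambda B_j$, which gives $\|z^{j+1}(h)\|\le B_{j+1}$. By the induction hypothesis,
$$\|Y_l-Y\|_{L^2}\le3\Lambda B_j2^{-l},\qquad\text{and hence}\qquad \|Y_l-Y_{l-1}\|_{L^2}\le9\Lambda B_j2^{-l}$$
for all $l\ge0$.

The sum of the $\overline D_l$ has mean $\mathbb EY_n$. Adding squared bias and variance, its mean square error as an estimate of $\mathbb EY$ is at most
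$$
\Lambda^2B_j^2\Big(9\cdot4^{-n}+81\sum_{l=0}^n4^{-l}6^{l-n}\Big)\le252\,\Lambda^2B_j^2\,4^{-n}\le B_{j+1}^2\,4^{-n}.
$$
Applying $\Pi_h$ does not increase the error. The number of calls is at most
$$\sum_{l=0}^n6^{n-l}\big(1+6\cdot28^j8^l\big)\le28^{j+1}8^n.$$
This completes the induction. Now take $n=\lceil\log_2(B_j/\sigma)\rceil$. ∎

### 4.2 The upper bound in Theorem 1

Equip the node-indexed vectors with the inner product
$$\langle x,y\rangle=\mathbb E\sum_t\langle x(h_t),y(h_t)\rangle.$$
The feasible set has squared diameter at most $4T$, and projection onto it acts node by node.

Suppose every $\nabla f_h$ is $L$-Lipschitz, with $L\ge1$ and $\|\nabla f_h(0)\|\le1$. Each decision appears in at most two stage costs along a path, so $J$ is $2L$-smooth. Its gradient is
$$
(\nabla J(x))(h)=\nabla_2f_h(x(h^-),x(h))+\mathbb E[\nabla_1f_{h'}(x(h),x(h'))\mid h].
$$
Start from a fixed feasible $x^0=x^{-1}$ and apply accelerated projected gradient descent:
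$$
y^j=x^j+\beta_j(x^j-x^{j-1}),\qquad x^{j+1}=\operatorname{Proj}\Big(y^j-\frac{\nabla J(y^j)}{2L}\Big).
$$
We use two standard guarantees [19, Theorems 10.34 and 10.42], each for explicit deterministic $\beta_j\in[0,1]$. In general,
$$J(x^j)-J^*\le \frac{4L\|x^0-x^*\|^2}{(j+1)^2}\le\frac{16LT}{j^2}.$$
In SC($\kappa$), the function $J$ is $1/\kappa$-strongly convex, $L=1$, and
$$J(x^j)-J^*\le\Big(1-\frac1{\sqrt{2\kappa}}\Big)^j\Big(J(x^0)-J^*+\frac{\|x^0-x^*\|^2}{2\kappa}\Big).$$
In all three classes, $f_h$ is 3-Lipschitz on the product of the unit balls. The last factor is therefore $O(T)$.

For Sm and SC($\kappa$), it follows that $j=O(K)$ iterations give regret at most $\varepsilon T/4$.

For Lip, first replace $f_h$ by its Moreau envelope $\min_u\{f_h(u)+\|\cdot-u\|^2/(2\varepsilon)\}$. The envelope is convex, 1-Lipschitz and $1/\varepsilon$-smooth, and it lies between $f_h-\varepsilon/2$ and $f_h$. Then $j=O(1/\varepsilon)$ iterations give regret at most $3\varepsilon T/4$ for the original costs.

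The pair $z^j=(x^j,x^{j-1})$ satisfies (10), with $\Pi_h$ the projection onto $X_t\times X_t$. The constant $\Lambda$ is absolute, because gradients are divided by $2L$.

At each stage, the controller estimates $z^j(h_t)$ by Lemma 8 with $\sigma=\varepsilon/24$ and plays the first component. This decision is feasible and nonanticipative. Estimation adds at most $6\sigma T=\varepsilon T/4$ to the regret. Each stage uses $e^{O(K)}\varepsilon^{-3}=e^{O(K)}$ calls. ∎

The numbers of projections and of gradient evaluations (proximal evaluations for Lip) obey the same bound.

### 4.3 The upper bound in Theorem 2

At a stage-$t$ node, define
$$V_h(x)=\min_{y\in X_t}\{f_h(x,y)+\overline V_h(y)\},\qquad \overline V_h(y)=\mathbb E[V_{h'}(y)\mid h],$$
with $\overline V_h=0$ at leaves. Fix $n$. We construct a routine $\mathrm{Cut}(h,x)$ that returns a random 1-Lipschitz affine function $g$ satisfying
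$$\mathbb Eg\le V_h\ \text{ everywhere},\qquad \mathbb Eg(x)\ge V_h(x)-4(T-t)/\sqrt n.$$

At a leaf, return a tangent to $V_h$ at $x$. At any other node, run $n$ steps of online projected subgradient descent on $X_t$. At the iterate $y_i$, sample a child $h'$, obtain $g_i=\mathrm{Cut}(h',y_i)$, and use the loss $f_h(x,\cdot)+g_i$. The losses are 2-Lipschitz and the diameter is at most 2. With step $n^{-1/2}$, the average online regret is at most $4/\sqrt n$ [20].

The function
$$U(x')=\min_{y\in X_t}\Big\{f_h(x',y)+\frac1n\sum_ig_i(y)\Big\}$$
is convex and 1-Lipschitz. By induction, $\mathbb EU\le V_h$. The induction hypothesis and the online regret bound also give
$$
\mathbb EU(x)\ge\frac1n\sum_i\mathbb E\big[f_h(x,y_i)+\overline V_h(y_i)\big]-\frac{4(T-t)}{\sqrt n}. \tag{11}
$$
Each bracket is at least $V_h(x)$, so a tangent to $U$ at $x$ is a valid output.

At the root, $\mathbb EU(0)\le J^*$. By (11) and convexity, the average iterate has expected suboptimality at most $4T/\sqrt n$. Take $n=\lceil16T^2/\varepsilon^2\rceil$. The total number of calls is at most $2n^{T-1}$. ∎

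### 4.4 Proof of Corollary 4

Here $x_t$ and $u_t$ denote the state and control of [1]. The optimal primal-dual policy solves a linear system $\mathcal Hz^*=p$. The operator $\mathcal H$ is self-adjoint for the inner product of Section 4.2. At each node it is a conditional expectation of a bounded linear function of the values at the parent, the node and a child.

Appendix A of [1] shows that $\|\mathcal H\|\le2L+1$. It also shows that the stage blocks of $\mathcal H^{-1}$ have norm at most $c_1\rho^{|t-t'|}$, where $c_1$ and $\rho<1$ depend only on $L,\alpha,\gamma$. Hence $\|\mathcal H^{-1}\|\le2c_1/(1-\rho)$. The constants below depend on the same three parameters.

The iteration $z\leftarrow z-(2L+1)^{-2}\mathcal H(\mathcal Hz-p)$, started at zero, therefore converges geometrically from an initial squared error $O(T)$. If the residual is stored as an extra component, each iteration consists of two steps of the form (10). For any $\tau\in(0,1/2]$, Lemma 8 then gives estimates with
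$$\mathbb E\sum_t\|(\hat x_t,\hat u_t)-(x_t^*,u_t^*)\|^2\le\tau T,$$
using $\tau^{-O(1)}$ calls per stage.

Apply the control $u_t=\hat u_t-\mathsf K_t(x_t-\hat x_t)$, where $\mathsf K_t$ is the stabilizing gain. The error $e_t=x_t-x_t^*$ starts at zero and satisfies
$$e_{t+1}=\big(A(\xi_{t+1})-B(\xi_{t+1})\mathsf K_t\big)e_t+B(\xi_{t+1})\nu_t,$$
where $\nu_t=\hat u_t-u_t^*+\mathsf K_t(\hat x_t-x_t^*)$.

Exponential stability gives $\sum\|e_t\|^2=O(\sum\|\nu_t\|^2)$ on every path. The same bound holds for $u_t-u_t^*=\nu_t-\mathsf K_te_t$. The objective is quadratic, and its first variation at the optimum vanishes in feasible directions. The regret is therefore $O(\tau T)$. Choose $\tau$ to be a small multiple of $\varepsilon$. ∎

## 5. Proof of Theorem 3

We use Shen's version of the interactive proof for PSPACE [21, 22]. With constant degree and a field of polynomial size, the prover has only polynomially many possible messages per round. We let the prover choose a probability distribution over messages. The verifier's consistency tests then become linear equations. Notation in this section is local.

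### 5.1 Arithmetization

Deciding a quantified Boolean formula $\Phi=Q_1z_1\cdots Q_mz_m\,\varphi$ is PSPACE-complete, where $\varphi$ is a conjunction of clauses with at most three literals. We may assume that each variable occurs at most five times. To arrange this, replace its occurrences by new innermost existential variables, linked to the original by a chain of equivalences.

Put $R=m(m+3)/2$, and let $q=2^k$ be the least power of two with $q\ge50R$. Over $\mathbb F_q$, define
$$F=\prod_{\text{clauses }\mathsf C}\Big(1-\prod_{l\in \mathsf C}(1-l)\Big),$$
reading $\neg z$ as $1-z$. This polynomial agrees with $\varphi$ on Boolean inputs and has degree at most five in each variable.

Write $P|_0$ and $P|_1$ for the substitutions $z_i=0$ and $z_i=1$. Define
$$
\forall_iP=P|_0\,P|_1,\qquad \exists_iP=1-(1-P|_0)(1-P|_1),\qquad \mathsf L_iP=(1-z_i)P|_0+z_iP|_1.
$$
Let $O_1,\dots,O_R$ be the sequence
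$$Q_1,\mathsf L_1,\ \ Q_2,\mathsf L_1,\mathsf L_2,\ \ \dots,\ \ Q_m,\mathsf L_1,\dots,\mathsf L_m.$$
Set $F_R=F$ and $F_{j-1}=O_jF_j$. The operators $\mathsf L_i$ preserve values on Boolean inputs, and each quantifier is applied to a multilinear polynomial. So every $F_j$ has individual degrees at most five, and $F_0$ is the truth value of $\Phi$.

Let $i_j$ be the index on which $O_j$ acts. Let $r_1,\dots,r_R$ be independent uniform field elements, each formed from $k$ fair bits. Start at $\rho^0=0\in\mathbb F_q^m$, and obtain $\rho^j$ from $\rho^{j-1}$ by setting coordinate $i_j$ to $r_j$.

Put $s_j=F_j(\rho^j)$. Let $g_j^*$ be the univariate polynomial obtained from $F_j$ by fixing all coordinates other than $i_j$ as in $\rho^{j-1}$. Then
$$
s_{j-1}=\Gamma_j(g_j^*),\qquad s_j=g_j^*(r_j). \tag{12}
$$
Here $\Gamma_j(g)$ is, according to the type of $O_j$,
$$g(0)g(1),\qquad 1-(1-g(0))(1-g(1)),\qquad\text{or}\qquad (1-a)g(0)+ag(1)\ \text{ with } a=\rho^{j-1}_{i_j}.$$
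Both $g_j^*$ and $\Gamma_j$ are determined before $r_j$ is revealed.

### 5.2 A linear program with random coefficients

Let $\mathcal G$ be the set of the $q^6$ univariate polynomials of degree at most five. The program chooses $\pi_j\in[0,1]^{\mathcal G}$ just before the bits of $r_j$ are revealed, one per stage. It chooses $p_j\in[0,1]^{\mathbb F_q}$ just after they are revealed. There are $T=1+kR$ stages.

The constraints are $p_0(s)=\mathbf 1[s=1]$ and
$$
\begin{aligned}
&\sum_g\pi_j(g)=1,\qquad \sum_g\mathbf 1[\Gamma_j(g)=s]\,\pi_j(g)=p_{j-1}(s),\\
&p_j(s)=\sum_g\mathbf 1[g(r_j)=s]\,\pi_j(g),\qquad
\omega=1-\sum_s\mathbf 1[F(\rho^R)=s]\,p_R(s),
\end{aligned} \tag{13}
$$
for all $j$ and $s$. The objective is $\mathbb E\omega$, with $\omega\in[0,1]$.

Each $\Gamma_j$ maps $\mathcal G$ onto $\mathbb F_q$, so every feasible partial solution extends. If $\Phi$ is true, take $\pi_j$ to be the point mass at $g_j^*$. By (12), this policy is feasible and gives $\omega=0$.

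### 5.3 Moving the randomness to the right-hand side

Every indicator in (13) is a function of bits already revealed. It has an AND/NOT circuit of fan-in at most two, polynomial size and depth $O(\log|\Phi|)$, constructible in polynomial time.

For the indicators not involving $F$, this holds because they depend on at most $k$ bits, so truth tables suffice. For $F(\rho^R)$, each clause factor depends on at most $3k$ bits. A table gives its discrete logarithm, or reports that it is zero. The logarithms are added in logarithmic depth by carry-save addition, and a final table recovers the product.

Introduce a variable in $[0,1]$ for each wire. Set an input wire equal to $\xi_t$ when that bit is revealed. Implement NOT by $u=1-a$. Implement each AND gate, and each product of an indicator $a$ with a decision variable $y$, by the McCormick constraints
$$
u+\sigma_1=a,\qquad u+\sigma_2=y,\qquad u-\sigma_3=a+y-1,\qquad u,\sigma_1,\sigma_2,\sigma_3\in[0,1]. \tag{14}
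$$
For $a\in\{0,1\}$ and $y\in[0,1]$, these constraints are feasible and force $u=ay$. Finally, copy earlier variables forward by equations, and pad all stages to a common dimension $n$. The result is an equivalent program of polynomial size in the form (2).

We also need a robust version of this equivalence. Consider any policy with values in $[0,1]^n$. Let $\Delta$ be the largest absolute violation of an equation of (2) along the realized path.

If $a$ is within $\zeta$ of a bit $a^*$, then (14) gives $|u-a^*y|\le\zeta+\Delta$. Thus the error of a gate is at most the sum of its input errors plus $\Delta$. Copying adds at most $T\Delta$. Since the circuits have logarithmic depth, there is an explicit $B=\mathrm{poly}(|\Phi|)$ such that all constraints of Section 5.2, with the exact indicators, hold to within $B\Delta$.

### 5.4 Soundness

Suppose $\Phi$ is false. Then $s_0=0$, so $p_0(s_0)\le B\Delta$.

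A polynomial $g\in\mathcal G$ different from $g_j^*$ agrees with $g_j^*$ in at most five points. Moreover, $r_j$ is uniform and independent of $(\pi_j,g_j^*)$. By (12) and (13),
$$
\mathbb E\,p_j(s_j)\le\mathbb E\,\pi_j(g_j^*)+\frac5q(1+B\,\mathbb E\Delta)+B\,\mathbb E\Delta.
$$
Since $\Gamma_j(g_j^*)=s_{j-1}$ and $\pi_j\ge0$, we also have $\pi_j(g_j^*)\le p_{j-1}(s_{j-1})+B\Delta$. Therefore
$$\mathbb E\,p_j(s_j)\le\mathbb E\,p_{j-1}(s_{j-1})+5/q+3B\,\mathbb E\Delta.$$
Sum over $j$, and use $\omega\ge1-p_R(s_R)-B\Delta$ and $5R/q\le0.1$. With $B'=(3R+2)B$, this gives
$$
\mathbb E\omega\ge0.9-B'\,\mathbb E\Delta. \tag{15}
$$
Feasible policies have $\Delta=0$. This proves part (a).

### 5.5 Linear-quadratic control

Rename the decisions of (2) as inputs $u_t\in[0,1]^n$, and drop the equations. Let $\chi_t=D_tu_{t-1}+E_tu_t-b_t(\xi_t)$ be the residual. Take the state at stage $t$ to be
$$\big(u_{t-1},\ b_t(\xi_t),\ \chi_{t-1}\big).$$
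It evolves linearly, with deterministic matrices and additive noise. The system matrix reads only the first two blocks and writes only the third, so $A_{t+1}A_t=0$.

Add one final stage so that $\chi_T$ appears in a state. Use the total cost
$$
\omega+3B'^2\sum_{t=1}^T\|\chi_t\|^2+\frac1{10n(T+1)}\sum_{t=1}^{T+1}\|u_t\|^2.
$$
If $\Phi$ is true, the truthful policy costs at most $0.1$. If $\Phi$ is false, (15) shows that every policy has expected cost at least
$$0.9+\mathbb E\big[3B'^2\Delta^2-B'\Delta\big]\ge0.9-\tfrac1{12}>0.8.$$
All data are polynomially bounded. This proves part (b). ∎

## 6. What remains open

Theorem 1 determines $\log N$ up to a constant factor. Theorem 2 determines the exponent of $\varepsilon$ exactly, but leaves a factor $T^{O(T)}$.

The dimension of our hard instances grows polynomially with $T$, $1/\varepsilon$ or $\kappa$. The case of a small fixed dimension, such as optimal stopping, is not settled here.

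The lower bounds also apply to any larger model with dynamics or coupling constraints. The upper bounds cover model (1) and the model of [1], but not general hard state constraints.
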